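\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\def\F{{\mathcal F}}
\def\S{{\mathcal S}}
\def\real{{\mathbb R}}
\def\e{\varepsilon}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dv}{div}
\def\step#1{\medskip\noindent$\underline{\text{Step #1}}$.\enspace}

\begin{document}

\title{Sharp isoperimetric estimates with mixed homogeneity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The isoperimetric problem for the Grushin gradient on $\real^n\times\real^m$ is
solved in all dimensions, with no symmetry hypothesis and with a Stein-Weiss
weight allowed in the volume. Extremal sets exist, are cylindrically symmetric,
and are unique up to translation and dilation. This determines the optimal
constant in the corresponding $L^1$ Sobolev inequality, in closed form when $n=1$.
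Pansu's conjecture on the Heisenberg group follows for sets invariant under a
single circle action. The main tool is a new symmetrization.
\end{abstract}
\maketitle

An embedding estimate has mixed homogeneity when its weights or its derivatives
single out one group of variables. For Stein-Weiss potentials of this kind,
Beckner \cite{B2} found the optimal constants for maps from $L^p$ to itself,
with the Grushin operator as a motivating example. Those constants come from
dilation invariance and Young's inequality. Off the diagonal that method is no
longer sharp and the question becomes geometric. Its basic case is the $L^1$
gradient estimate. For $w=(x,v)\in\real^n\times\real^m$, $n,m\ge1$ and
$\gamma\ge0$, put
\[
\nabla_\gamma=(|v|^\gamma\nabla_x,\nabla_v),\qquad Q=m+(1+\gamma)n .
\]
The aim is to find the optimal constant $K$ in
\begin{equation}\label{sob}
K\Big[\int_{\real^{n+m}}|f|^q\,|v|^{-b}\,dw\Big]^{1/q}
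\le\int_{\real^{n+m}}|\nabla_\gamma f|\,dw,\qquad
0\le b<1,\quad q=\frac{Q-b}{Q-1}.
\end{equation}
The limit $b=1$ is the diagonal Hardy inequality, and $b=0$ is the Sobolev
inequality for the Grushin gradient. The classical case is excluded by assuming
$\gamma+b>0$ throughout.

\subsection*{The isoperimetric problem}
For a measurable set $E$ let $\mu(E)=\int_E|v|^{-b}\,dw$ and
\[
P(E)=\sup\Big\{\int_E\big(|v|^\gamma\dv_x\xi+\dv_v\eta\big)\,dw:\
(\xi,\eta)\in C^1_c,\ |\xi|^2+|\eta|^2\le1\Big\}.
\]
Define $K$ as the largest constant for which
\begin{equation}\label{iso}
P(E)\ge K\,\mu(E)^{1/q}\qquad\text{whenever }\mu(E)<\infty .
\end{equation}
A set with $0<\mu(E)<\infty$ that gives equality is called extremal. Sets are
identified modulo null sets. Inequality \eqref{iso} is invariant under
translations in $x$ and under the dilations
$(x,v)\to(\lambda^{1+\gamma}x,\lambda v)$.

For $b=0$, Monti and Morbidelli \cite{MM} solved this problem in the plane.
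Franceschi and Monti \cite{FM} treated higher dimensions under the hypothesis,
when $m\ge2$, that the competing sets are radial in $v$. In that class they proved
existence and cylindrical symmetry of minimizers, and for $n=1$ they found the
minimizer. For general sets the inequality has been known without its optimal
constant; see \cite{He} for a recent account. I know of no earlier work that
removes the radial hypothesis or proves uniqueness for $n\ge2$. Both are done
here. For sharp $L^2$ estimates see \cite{B1} and \cite{DSWZ}.

\subsection*{Cylindrical sets}
Write $\per$ for Euclidean perimeter, $B_r$ for the centered ball in $\real^m$,
$\sigma=|S^{m-1}|$ (so $\sigma=2$ if $m=1$), and $\omega$ for the volume of the
unit ball in $\real^n$. The isoperimetric function of $\real^n$ is
$I(a)=n\omega^{1/n}a^{1-1/n}$ for $a>0$, with $I(0)=0$. For $a\ge0$ of locally
bounded variation on $(0,\infty)$, with singular derivative $d^sa$, set
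\begin{gather*}
E_a=\{(x,v):\omega|x|^n<a(|v|)\},\qquad
\mu(E_a)=\sigma\int_0^\infty r^{m-1-b}a\,dr,\\
\F(a)=\sigma\int_0^\infty r^{m-1}\sqrt{a'^2+r^{2\gamma}I(a)^2}\;dr
+\sigma\int_0^\infty r^{m-1}|d^sa| .
\end{gather*}
Integration by parts in polar coordinates gives
\begin{equation}\label{PF}
P(E_a)\le\F(a).
\end{equation}
Call $a$ a \emph{profile} if it is right continuous, non-increasing and tends to
$0$ at infinity. The standard facts on BV functions used below are in \cite{AFP}.

The difficulty is that the $x$-derivative carries the weight $|v|^\gamma$, so the
slices $E_x=\{v:(x,v)\in E\}$ should be symmetrized with respect to
$|v|^\gamma dv$. This enlarges them and may increase their perimeter. But it does
not increase the \emph{ratio} of perimeter to volume. The loss can therefore be
recovered by compressing in $x$.

\begin{thm}\label{thm1}
{\bf (symmetrization)}
If $0<\mu(E)<\infty$ and $P(E)<\infty$, there is a profile $a$ with
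\[
\mu(E_a)=\mu(E),\qquad P(E_a)=\F(a)\le P(E).
\]
\end{thm}

\begin{proof}
Put $M(x)=\int_{E_x}|v|^\gamma dv$ and $L(x)=\per(E_x)$.

\step1
It is shown first that $M\in BV_{\rm loc}(\real^n)$, that $\{M>t\}$ has finite
measure for $t>0$, and that
\begin{equation}\label{slice}
\int_{\real^n}\sqrt{L^2+|\nabla M|^2}\;dx+|D^sM|(\real^n)\le P(E),
\end{equation}
where $DM=\nabla M\,dx+D^sM$ is the Lebesgue decomposition.

The pair $(D_x(|v|^\gamma1_E),D_v1_E)$ is a vector measure of total variation
$P(E)$. Project its variation, and the variations of its two components, onto
$\real^n$. Call the results $\lambda,\lambda_1,\lambda_2$. Then
$c_1\lambda_1+c_2\lambda_2\le\lambda$ whenever $c_1^2+c_2^2=1$.

Mollify $1_E$. Along a subsequence the slices converge in $L^1_{\rm loc}$ for
almost every $x$. Lower semicontinuity and Fatou's lemma then give
$L\,dx\le\lambda_2$.

Next take cutoffs $0\le\chi_k(v)\uparrow1$ and let
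$M_k(x)=\int_{E_x}\chi_k|v|^\gamma dv$. Then $M_k\in L^1$ because
$\mu(E)<\infty$, and test fields $\chi_k(v)\xi(x)$ show that
$|DM_k|\le\lambda_1$. For $n\ge2$ the Sobolev inequality bounds $M_k$ in
$L^{n/(n-1)}$. For $n=1$ one has $M_k(x)\le\lambda_1\{x':|x'|\ge|x|\}$ a.e.
In both cases $M=\lim M_k$ is locally integrable, its level sets have finite
measure, and $|DM|\le\lambda_1$.

So $c_1|DM|+c_2L\,dx\le\lambda$. Comparing densities and singular parts for a
countable dense set of $(c_1,c_2)$ yields \eqref{slice}.

\step2
Define $\rho(x)$ by $\int_{B_\rho}|v|^\gamma dv=M(x)$. Write
$d\mu_0=|v|^{-b}dv$, and where $\rho>0$ let
$\theta(x)=\mu_0(E_x)/\mu_0(B_\rho)$. Let $B_{\rho_0}$ have the same Lebesgue
measure as $E_x$. Since $|v|^\gamma$ is non-decreasing and $|v|^{-b}$ is
non-increasing,
\[
\rho_0\le\rho,\qquad \mu_0(E_x)\le\mu_0(B_{\rho_0}).
\]
Hence $0<\theta\le1$. The isoperimetric inequality in $\real^m$ and $b<1$ give
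\begin{equation}\label{ratio}
L\ge\sigma\rho_0^{m-1}=(m-b)\rho_0^{b-1}\mu_0(B_{\rho_0})
\ge(m-b)\rho^{b-1}\mu_0(E_x)=\theta\,\sigma\rho^{m-1}.
\end{equation}
Equality throughout forces $\rho_0=\rho$ and $\mu_0(E_x)=\mu_0(B_\rho)$. One of
the two weights is strictly monotone, so then $E_x=B_\rho$.

\step3
Let $U_r=\{x:\rho(x)>r\}$ and define the compressed profile
\[
a(r)=\int_{U_r}\theta\,dx .
\]
The measure $|da|$ is the image of $\theta\,dx$ under $\rho$. By Fubini's theorem
\[
\mu(E_a)=\int_{\{\rho>0\}}\theta\,\mu_0(B_\rho)\,dx=\mu(E).
\]
Since $\theta\le1$, also $I(a(r))\le I(|U_r|)\le\per(U_r)$.

\step4
Choose a Borel function $\phi:[0,\infty)\to[0,\pi/2]$ with
$\cot\phi=|a'|/(r^\gamma I(a))$ a.e.\ on $\{a>0\}$. Take $\phi=0$ at the origin,
on $\{a=0\}$, and on a null set carrying $d^sa$. With
$d\nu=\sigma r^{m+\gamma-1}dr$,
\[
\F(a)=\sigma\int r^{m-1}\cos\phi\,|da|+\int\sin\phi\;I(a)\,d\nu .
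\]
By Step 3 and \eqref{ratio},
\begin{equation}\label{ch1}
\F(a)\le\int_{\real^n}\cos\phi(\rho)\,L\,dx+\int\sin\phi(r)\per(U_r)\,d\nu(r).
\end{equation}
The coarea formula reads $|DM|(Z)=\int\per(U_r;Z)\,d\nu(r)$ for Borel sets $Z$.
Let $N$ be a Borel null set that carries $D^sM$ and outside of which every point
is a Lebesgue point of $M$. A point $x\notin N$ lies on the reduced boundary of
$U_r$ only if $\rho(x)=r$. The last term of \eqref{ch1} therefore equals
\begin{equation}\label{ch2}
\int_{\real^n}\sin\phi(\rho)\,|\nabla M|\,dx+\int\sin\phi(r)\per(U_r;N)\,d\nu(r).
\end{equation}
The second integral is at most $|D^sM|(\real^n)$. Schwarz's inequality and
\eqref{slice} now give $\F(a)\le P(E)$. Applied to $E_a$, the construction
returns $a$. Together with \eqref{PF} this shows $P(E_a)=\F(a)$.
\end{proof}

For $n=1$ the reduced problem is solved by a calibration of the kind used on the
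Heisenberg group in \cite{DGN} and \cite{R}. When $b=0$ the resulting set is the
one found in \cite{MM} and \cite{FM}.

\begin{thm}\label{thm2}
{\bf (optimal constants)}
For $n=1$, $m\ge1$ and $\delta=1-b$, with $1/q+1/q'=1$,
\begin{gather}
K=(Q-b)\Big(\frac{m-b}{Q-1}\Big)^{1/q}\Big(\frac\kappa\delta\Big)^{1/q'},
\label{K}\\
\kappa=\frac{\pi^{(m+1)/2}}{\delta\,\Gamma(\frac m2)}
\left[\Gamma\Big(\frac{Q-1}{2\delta}\Big)\Big/
\Gamma\Big(\frac{Q-1}{2\delta}+\frac32\Big)\right].\notag
\end{gather}
The extremal sets of the form $E_a$, with $a$ a profile, are the dilates of
\begin{equation}\label{bubble}
\Big\{(x,v):\ |v|<1,\ \ |x|<\int_{|v|}^1
\frac{r^{\gamma+\delta}}{\sqrt{1-r^{2\delta}}}\,dr\Big\}.
\end{equation}
\end{thm}

\begin{proof}
Here $I(a)=2$ for $a>0$ and $Q-1=m+\gamma$. If $0<\F(a)<\infty$, then
$R=\sup\{r:a(r)>0\}$ is finite and positive. Put $c=(r/R)^\delta$. Schwarz's
inequality gives
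\begin{align*}
\F(a)&\ge\sigma\int r^{m-1}c\,|da|+2\sigma\int_0^Rr^{Q-2}\sqrt{1-c^2}\;dr\\
&=(m-b)R^{-\delta}\mu(E_a)+\kappa R^{Q-1}.
\end{align*}
The minimum of the last expression over $R>0$ is $\mu(E_a)^{1/q}$ times the right
side of \eqref{K}. It is attained exactly when
\begin{equation}\label{optR}
\delta(m-b)R^{-\delta}\mu(E_a)=(Q-1)\kappa R^{Q-1}.
\end{equation}
Equality in Schwarz's inequality means that $-a'=2r^\gamma c/\sqrt{1-c^2}$ on
$(0,R)$ and that $d^sa$ is at most a jump at $R$. With no jump, the two sides of
\eqref{optR} both equal
\[
2\sigma\delta\int_0^Rr^{Q-2}\frac{c^2}{\sqrt{1-c^2}}\,dr ,
\]
the right side after an integration by parts. A jump would increase the left side
only. So the equality cases are the dilates of \eqref{bubble}, and
Theorem~\ref{thm1} extends the inequality to all sets.
\end{proof}

In general, describe a cylindrical set as $\{|v|<R,\ |x|<s(|v|)\}$, so that
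$a=\omega s^n$ on $(0,R)$. For $H>0$ consider the following problem for smooth
functions $s>0$ and $0<\phi<\pi/2$ on an interval $(0,R)$ of unknown finite
length:
\begin{equation}\label{ode}
\begin{gathered}
\frac{ds}{dr}=-r^\gamma\cot\phi,\qquad s(R-)=0,\qquad\phi(R-)=0,\\
r^{m-1}\cos\phi=\int_0^r\Big(Ht^{m-1-b}
-(n-1)\,t^{m-1+\gamma}\,\frac{\sin\phi}{s}\Big)dt .
\end{gathered}
\end{equation}

\begin{thm}\label{thm3}
{\bf (solution of the isoperimetric problem)}
Let $n,m\ge1$, $\gamma\ge0$, $0\le b<1$ and $\gamma+b>0$. Then $K>0$, and problem
\eqref{ode} has exactly one solution for each $H>0$. The extremal sets for
\eqref{iso} are precisely the translates in $x$ and the dilates of the bounded
set $\{|v|<R,\ |x|<s(|v|)\}$ that this solution defines.
\end{thm}

\begin{proof}
By Theorem~\ref{thm1} and dilation there is a minimizing sequence of profiles
$a_j$ with $\mu(E_{a_j})=1$. Monotonicity gives
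\[
\sigma r^{m-1}a_j(r)\le\F(a_j),\qquad
\frac{\sigma r^{m+\gamma}}{m+\gamma}\,I(a_j(r))\le\F(a_j).
\]
The first estimate bounds $r^{m-1-b}a_j$ by $Cr^{-b}$. The second bounds the
supports if $n=1$, and gives $a_j\le Cr^{-(m+\gamma)n/(n-1)}$ if $n\ge2$. By
Helly's theorem and dominated convergence, a subsequence tends to a profile $a$
with $\mu(E_a)=1$. Since $P$ is lower semicontinuous, $K=P(E_a)=\F(a)>0$.

Every extremal profile solves \eqref{ode} for some $H>0$, and \eqref{ode} has at
most one solution for each $H$. For $n=1$ the first fact is in
Theorem~\ref{thm2}, and the second is immediate because
$\cos\phi=Hr^\delta/(m-b)$. For $n\ge2$ both are proved in the Appendix. Dilation
multiplies $H$ by $\lambda^{b-1}$. So every $H$ occurs, and the extremal profile
is unique up to dilation.

Now let $E$ be any extremal set and $a$ its profile from Theorem~\ref{thm1}. Then
$a$ is extremal, so it is continuous and $0<\phi<\pi/2$ on $(0,R)$. In particular
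$\rho<R$ a.e. All inequalities in Step 4 are equalities, with these consequences:
\begin{itemize}
\item Equality holds in \eqref{ratio} a.e.\ on $\{\rho>0\}$. So $E_x=B_{\rho(x)}$
and $\theta=1$ there.
\item For a.e.\ $r<R$, $\per(U_r)=I(|U_r|)$. So $U_r$ is a ball of radius $s(r)$.
\item Since $\sin\phi<1$ in \eqref{ch2}, $D^sM=0$.
\item $|\nabla M|=L\tan\phi(\rho)$, that is $|s'(\rho)|\,|\nabla\rho|=1$, a.e.\ on
$\{\rho>0\}$.
\end{itemize}
For $0<r_1<r_2<R$, the last two facts show that the function
$s(\min\{\max\{\rho,r_1\},r_2\})$ has a $1$-Lipschitz representative. It equals
$s(r_2)$ on $U_{r_2}$ and $s(r_1)$ off $U_{r_1}$. So $U_{r_1}$ contains the
neighborhood of $U_{r_2}$ of width $s(r_1)-s(r_2)$. Thus the balls $U_r$ are
concentric, and $E$ is a translate of $E_a$.
\end{proof}

\begin{cor}\label{cor1}
{\bf (sharp Sobolev inequality)}
Inequality \eqref{sob} holds for $f\in\S(\real^{n+m})$, and its optimal constant
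is $K=P(E)\mu(E)^{-1/q}$, where $E$ is the set in Theorem~\ref{thm3}. For $n=1$
the constant is \eqref{K}.
\end{cor}

\begin{proof}
Minkowski's inequality, \eqref{iso} and the coarea formula give
\[
K\|f\|_{L^q(\mu)}\le K\int_0^\infty\mu(|f|>t)^{1/q}\,dt
\le\int_0^\infty P(|f|>t)\,dt\le\int|\nabla_\gamma f|\,dw .
\]
The set $E$ is bounded and has finite Euclidean perimeter, and $|v|^\gamma$ is
continuous. So mollifications $f_j$ of $1_E$ satisfy
$\limsup\int|\nabla_\gamma f_j|\,dw\le P(E)$. They also converge to $1_E$ in
$L^q(\mu)$.
\end{proof}

The case $\gamma=1$, $b=0$ bears on Carnot geometry. Let $J_1,\dots,J_n$ be
anticommuting skew-symmetric orthogonal matrices on $\real^m$. They define a group
of Heisenberg type with horizontal gradient
\[
\nabla_Hf=\nabla_vf+\sum_j(\partial_{x_j}f)\,J_jv .
\]
Its perimeter $P_H(E)$ is the supremum of $\int_E\dv_HV\,dw$ over
$V\in C^1_c(\real^{n+m};\real^m)$ with $|V|\le1$, where
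$\dv_HV=\dv_vV+\sum_j\partial_{x_j}\langle J_jv,V\rangle$. The Heisenberg group
$\mathbb H^d$ is the case $n=1$, $\real^m=\mathbb C^d$, $J_1=i$.

Pansu \cite{P} conjectured the shape of the isoperimetric sets in $\mathbb H^1$,
and the conjecture extends to $\mathbb H^d$. It is known in $\mathbb H^1$ for
$C^2$ sets \cite{RR} and for convex sets \cite{MR}. In $\mathbb H^d$ it is known
for sets that contain a centered horizontal disc and lie in the cylinder over it
\cite{R}, and for sets that are radial in $v$ \cite{M}. The next result replaces
radial symmetry by invariance under one circle, which is a weaker hypothesis for
all $d\ge2$.

\begin{cor}\label{cor2}
{\bf (Heisenberg groups)}
Let $E$ have finite measure and be invariant under $v\to e^{\tau J_j}v$ for all
$\tau$ and $j$. Then $P_H(E)\ge K|E|^{1-1/Q}$. For $|E|>0$, equality holds exactly
for the sets of Theorem~\ref{thm3} with $\gamma=1$, $b=0$. In particular, if
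$E\subset\mathbb H^d$ is invariant under $v\to e^{i\tau}v$ and $Q=2d+2$, then
\[
P_H(E)\ge Q\Big(\frac{Q-2}{Q-1}\Big)^{1-1/Q}
\left[\frac{\pi^{d+1/2}\,\Gamma(d+\frac12)}{\Gamma(d)\,\Gamma(d+2)}\right]^{1/Q}
|E|^{1-1/Q},
\]
and the extremals are the vertical translates and dilates of Pansu's set
\[
\big\{\,|v|<1,\ \ 2|x|<\arccos|v|+|v|\sqrt{1-|v|^2}\,\big\}.
\]
\end{cor}

\begin{proof}
It suffices to show $P_H(E)=P(E)$. Cutting off a test field on $|v|<\e$ costs
$O(\e^{m-1})$, and $m\ge2$. So in both perimeters the fields may be taken to vanish
near $v=0$. The vectors $e_j=J_jv/|v|$ are orthonormal. For any test function
$\psi$, invariance of $E$ gives
\[
\int_E\dv_v(\psi J_jv)\,dw=\int_E\langle J_jv,\nabla_v\psi\rangle\,dw=0 .
\]
Hence in the definition of $P(E)$ one may take $\eta$ orthogonal to all $e_j$.
Such pairs $(\xi,\eta)$ correspond bijectively to fields
$V=\eta+\sum\xi_je_j$. Here $|V|^2=|\xi|^2+|\eta|^2$, and by the same identity
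$\int_E\dv_HV\,dw=\int_E(|v|\dv_x\xi+\dv_v\eta)\,dw$.
\end{proof}

\begin{remark}
For $n\ge2$ the constant $K$ is determined by the unique solution of \eqref{ode},
but no closed form is claimed. The symmetrization is specific to the $L^1$
gradient norm. It does not give optimal constants for $L^p$ gradients with $p>1$,
nor for the off-diagonal Pitt and Stein-Weiss inequalities of \cite{B2}.
Corollary~\ref{cor2} does not settle Pansu's conjecture for sets with no symmetry.
\end{remark}

\section*{Appendix}

Two facts remain to be proved for $n\ge2$: extremal profiles solve \eqref{ode},
and \eqref{ode} has at most one solution. The first section derives the equation
from the one-dimensional variational problem; for $b=0$ compare \cite{FM}. The
second bounds the curvature of any solution from both sides. The third uses these
bounds to compare two solutions at points with parallel normals. The argument was
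suggested by the use of scaling variations in Kwong's uniqueness theorem for ground
states \cite{Kw}.

\section*{1. The Euler-Lagrange equation}

Let $a=\omega s^n$ be an extremal profile, $R=\sup\{r:a(r)>0\}\le\infty$, and
$H=\F(a)/(q\,\mu(E_a))$. Let $\phi$ be as in Theorem~\ref{thm1}, and put
$c=\cos\phi$ and
\[
g=Hr^{m-1-b}-(n-1)\,r^{m-1+\gamma}\sin\phi/s .
\]
By \eqref{PF} and \eqref{iso}, the function
$\F(a+\tau\zeta)-K\mu(E_{a+\tau\zeta})^{1/q}$ has a minimum at $\tau=0$ for each
variation $\zeta$ used below.

\step1
Take $\zeta\in C_c^\infty([0,R))$. Since $I'(a)=(n-1)/s$, the first variation is
$-\int r^{m-1}c\,\zeta'dr=\int g\zeta\,dr$. Therefore
\begin{equation}\label{int}
r^{m-1}c=\int_0^rg\,dt,\qquad\text{and so}\qquad c\le\frac{H}{m-b}\,r^{1-b}.
\end{equation}
After a change on a null set, $c$ is continuous on $(0,R)$. Suppose $c(r)=1$ at
some $r<R$. Then $\sin\phi$ vanishes at $r$, so $g$ is continuous there, and by
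\eqref{int}
\[
c'(r)=Hr^{-b}-(m-1)/r\ge(1-b)/r>0 .
\]
This contradicts $c\le1$. Hence $c<1$ on $(0,R)$.

\step2
Let $Z=[r_0,r_1]$ with $r_0>0$, $r_1<\infty$ and $a(r_1-)>0$. Take
$\zeta(r)=|d^sa|(Z\cap(r,\infty))$. The first variation and \eqref{int} give
\[
\int_Zr^{m-1}|d^sa|=\int g\zeta\,dr=\int_Zr^{m-1}c\,|d^sa| .
\]
So $d^sa=0$ on $(0,R)$, and $c(R-)=1$ if $a$ has a jump at $R$. It follows that
$s$ and $c$ are smooth on $(0,R)$, with
\[
s'=-\frac{r^\gamma c}{\sqrt{1-c^2}},\qquad
c'=Hr^{-b}-\frac{(m-1)c}{r}-(n-1)\frac{r^\gamma\sqrt{1-c^2}}{s}.
\]
At a zero of $c$ one would have $c'=0$ and
$c''=-bHr^{-b-1}-(n-1)\gamma r^{\gamma-1}/s<0$, which contradicts $c\ge0$. Thus
$0<\phi<\pi/2$. Also $c\to0$ as $r\to0$, so $s_0=s(0+)$ is finite.

\step3
Suppose $R=\infty$. Then $s\to0$ at infinity. Since
$\int r^\gamma\cot\phi\,dr=s_0$, the set $\{r>1:\phi<\pi/4\}$ has finite measure.
For large $r$, \eqref{int} gives
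\[
r^{m-1}c\le\frac H{m-b}\,r^{m-b}-C\,\frac{r^{m+\gamma}}{s(r/2)}<0
\]
with a constant $C>0$. This is impossible, so $R<\infty$.

\step4
Suppose $s(R-)>0$. Then $c(R-)=1$, and \eqref{int} gives $H\ge(m-b)R^{b-1}$. Take a
smooth $\zeta(x)\ge0$ with compact support in $|x|<s(R-)$ and $\int\zeta=1$. For
small $\tau>0$, add to $E_a$ the set $\{R\le|v|<R+\tau\zeta(x)\}$. To first order
$P$ increases by $\tau\sigma(m-1)R^{m-2}$ and $\mu$ by $\tau\sigma R^{m-1-b}$.
Extremality gives $H\le(m-1)R^{b-1}$, which contradicts $b<1$. Hence $s(R-)=0$.
The remaining condition $\phi(R-)=0$ follows from \eqref{bottom} below, whose
derivation does not use it.

\section*{2. Curvature estimates}

Consider any solution of \eqref{ode} with $n\ge2$. As above $s_0=s(0+)<\infty$. Set
\[
y=\frac{r^{1+\gamma}}{1+\gamma},\qquad A=\frac{m-1}{1+\gamma},\qquad
\e=\frac{b+\gamma}{1+\gamma}\in(0,1),\qquad h=Hr^{-b-\gamma}.
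\]
Thus $h$ is a constant multiple of $y^{-\e}$. Parametrize the curve $(y,s)$ by arc
length, starting at $s=0$. From now on primes denote arc length derivatives, so
$y'=-\sin\phi$ and $s'=\cos\phi$. Put
\[
k_1=\phi',\quad k_2=\frac{\sin\phi}{s},\quad k_3=\frac{\cos\phi}{y},\qquad
p=\frac{\sin\phi}{y}>0,\quad t=\frac{\cos\phi}{s}>0 .
\]
The equation becomes $k_1+(n-1)k_2+Ak_3=h$. Differentiation gives
\begin{equation}\label{der}
\begin{gathered}
k_2'=t(k_1-k_2),\qquad k_3'=-p(k_1-k_3),\qquad h'=\e ph,\\
k_1'=\e ph+Ap(k_1-k_3)-(n-1)t(k_1-k_2).
\end{gathered}
\end{equation}
Integration from the two ends of the curve gives
\begin{align}
s^{n-1}\sin\phi&=\int_0^s(h-Ak_3)\,s^{n-1}\,ds,\label{bottom}\\
y^A\cos\phi&=\int_0^y\big(h-(n-1)k_2\big)\,y^A\,dy.\label{top}
\end{align}
At the initial point, \eqref{bottom} shows that $\phi\to0$ and that $k_1$ and $k_2$
both tend to the value of $(h-A/y)/n$ there. At the terminal point $y\to0$,
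$\phi\to\pi/2$ and $h\to\infty$, and \eqref{top} shows that
\begin{equation}\label{lim}
k_2\to\frac1{s_0},\qquad
\frac h{A+1-\e}-k_3\to\frac{n-1}{(A+1)s_0},\qquad
k_1=\frac{(1-\e)h}{A+1-\e}+O(1).
\end{equation}

\begin{lem}\label{lem1}
Let $F$ and $G$ be $C^1$ along the open curve, bounded near the initial point, and
with non-negative lower limits at the terminal point. If
\[
F'\ge-ntF+ApG,\qquad G'=(A+1)pG-(n-1)tF,
\]
then $F\ge0$ and $G\ge0$.
\end{lem}

\begin{proof}
The functions $F_1=y^As^{n-1}F$ and $G_1=y^As^{n-1}G$ have non-negative lower
limits at both ends. They satisfy
\[
F_1'\ge-tF_1+Ap(G_1-F_1),\qquad G_1'=pG_1+(n-1)t(G_1-F_1).
\]
Suppose $\min\{F_1,G_1\}$ takes a negative value. Then it has a negative minimum at
an interior point. If $F_1$ attains this minimum, the first relation gives
$F_1'>0$ there. If $G_1$ attains it, the second gives $G_1'<0$. Both are
impossible.
\end{proof}

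\begin{lem}\label{lem2}
Along the curve, $\;0\le k_1-k_2\le\e\,p\tan\phi$.
\end{lem}

\begin{proof}
For the lower bound take
\[
F=k_1-k_2,\qquad G=k_1-k_3+\frac{\e h}{A+1-\e}.
\]
By \eqref{der},
\[
F'=-ntF+ApG+\frac{\e(1-\e)}{A+1-\e}\,ph,\qquad G'=(A+1)pG-(n-1)tF .
\]
By \eqref{lim}, at the terminal point $F\to+\infty$ and
\[
G=(A+1)\Big(\frac h{A+1-\e}-k_3\Big)-(n-1)k_2\to0 .
\]
Lemma~\ref{lem1} gives $k_1\ge k_2>0$.

For the upper bound take
\[
F=\e\,p\tan\phi-(k_1-k_2),\qquad G=(1-\e)k_3-k_1 .
\]
Use \eqref{der} with the identities $tp\tan\phi=pk_2$ and
$(p\tan\phi)'=p\,[k_1(2+\tan^2\phi)+p\tan\phi]$. The result is
\begin{align*}
F'&=-ntF+ApG+\e p\,\big[k_1\sec^2\phi+k_2+p\tan\phi\big],\\
G'&=(A+1)pG-(n-1)tF .
\end{align*}
The bracket is positive by the first part. At the terminal point $p\tan\phi$ has
order $y^{\e-2}$ and $k_1$ has order $y^{-\e}$, so $F\to+\infty$. By \eqref{lim},
$G\to(n-1)\e/((A+1)s_0)>0$. Lemma~\ref{lem1} applies again.
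\end{proof}

\section*{3. Uniqueness}

Since $k_1>0$, the angle $\phi\in(0,\pi/2)$ can serve as the parameter. Denote its
derivative by a dot. Put
\[
X=yh,\qquad Y=y/s,\qquad Z=yk_1=X-A\cos\phi-(n-1)Y\sin\phi>0 .
\]
Then
\begin{equation}\label{XY}
Z\dot X=-(1-\e)X\sin\phi,\qquad Z\dot Y=-Y(\sin\phi+Y\cos\phi).
\end{equation}
The upper bound in Lemma~\ref{lem2} reads
\begin{equation}\label{key}
Z\cos\phi\le\e\sin^2\phi+Y\sin\phi\cos\phi .
\end{equation}
At the two ends, $Z(0)=(X(0)-A)/n$, and $X/\cos\phi\to A+1-\e$ as $\phi\to\pi/2$.

Take two solutions with the same $H$, indexed by $1$ and $2$, and suppose
$X_1(0)>X_2(0)$. Then $Z_1>Z_2$ near $\phi=0$. As long as this inequality holds,
\eqref{XY} shows that $X_1/X_2$ increases.

Suppose $Z_1=Z_2=Z$ for the first time at some $\phi\in(0,\pi/2)$. There
\[
(n-1)(Y_1-Y_2)\sin\phi=X_1-X_2>0 .
\]
Differentiate the definition of $Z$ and use \eqref{XY} to obtain, at that point,
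\[
Z(\dot Z_1-\dot Z_2)=(n-1)(Y_1-Y_2)
\big[\e\sin^2\phi+(Y_1+Y_2)\sin\phi\cos\phi-Z\cos\phi\big].
\]
The right side is positive by \eqref{key}, which is impossible at a first zero of
$Z_1-Z_2$. So $X_1/X_2$ increases on all of $(0,\pi/2)$ from a value greater than
one. But its limit at $\pi/2$ is one. This contradiction, and the same one with the
indices exchanged, show that $X_1(0)=X_2(0)$.

The two curves therefore start at the same point $(y_0,0)$. Near that point
regard $y$ and $\phi$ as functions of $s$. They satisfy \eqref{bottom} and
$y=y_0-\int_0^s\tan\phi\,ds$. Let $D(s)$ be the supremum of
$|y_1-y_2|+|\phi_1-\phi_2|$ over $(0,s)$. The two integral equations give
$D(s)\le CsD(s)$, so the curves agree for small $s$. Away from the axes the
equation is regular, so they agree everywhere. This completes the proof of
Theorem~\ref{thm3}.

\end{document}
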